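\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\End}{End}
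\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}

\title[Brauer classes on reductions of K3 surfaces]{A short proof of the vanishing of Brauer classes on reductions of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Maulik and Tayou that a Brauer class on a K3 surface over a number field dies on infinitely many reductions. We need no condition on the transcendental lattice, on the order of the class, or on the primes of bad reduction. As in the original argument, vanishing over the residue field, rather than over its algebraic closure, is obtained in general after a finite extension of the base field.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a number field $K$, a K3 surface $X/K$ and a class $\alpha\in\Br(X)$. At almost every prime $\fP$ of $K$, the pair $(X,\alpha)$ reduces to a K3 surface $X_\fP$ over the residue field and a class $\alpha_\fP\in\Br(X_\fP)$. Frei, Hassett and V\'arilly-Alvarado \cite{FHV} asked whether the set
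\[\cS(X,\alpha)=\{\fP\mid \alpha_\fP=0\}\]
is infinite. Maulik and Tayou \cite[Theorem 1.1]{MT} treat this question under two assumptions: the transcendental lattice has rank other than $2$ and $4$, and the order of $\alpha$ in $\Br(X_{\overline K})$ is prime to the discriminant of that lattice and to the primes of bad reduction.

We give a shorter proof, in which these assumptions play no role. Let $K_0/K$ be the finite Galois extension cut out by the Galois module $H^2(X_{\overline K},\mu_3)$.

\begin{theorem}\label{main}
Let $X$ and $\alpha$ be arbitrary.
\begin{enumerate}
\item For infinitely many $\fP$, the class $\alpha_\fP$ vanishes on the geometric fiber $X_{\overline\fP}$.
\item The set $\cS(X_{K'},\alpha)$ is infinite for every finite extension $K'$ of $K_0$.
\item The set $\cS(X,\alpha)$ is itself infinite if no prime $q\leq 19$ divides both $[K_0:K]$ and the order of $\alpha$ in $\Br(X)$.
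\end{enumerate}
\end{theorem}

\begin{remark}\label{basefield}
The statement in \cite{MT} mentions no extension of $K$, but its proof makes one \cite[\S 2.4]{MT}. That proof constructs a divisor class on $X_{\overline\fP}$ and then descends to the residue field by \cite[Lemma 4.4]{FHV}, which uses that Frobenius fixes the class. This is automatic when $K=K_0$, but not in general. What the argument of \cite{MT} establishes, under its two assumptions, is therefore (1) and its consequence (2). This is the sense in which we reprove and extend the theorem. Outside case (3), we do not prove that $\cS(X,\alpha)$ is infinite over the original field $K$, and we do not see how to extract this from \cite{MT}.
\end{remark}

\subsection{Prior work}
When the transcendental Hodge structure has odd dimension over a totally real endomorphism field, $\cS(X,\alpha)$ contains a set of positive density \cite[Theorem 1.1]{FHV}. In general it can have density zero. The method for finding such sparse primes is due to Charles \cite{Charles}, who compared the height of a Hecke orbit on the modular curve \cite{Autissier} with its local contributions; see \cite{DFW} for a recent quantitative version. Shankar, Shankar, Tang and Tayou \cite{SSTT} carried the method over to orthogonal Shimura varieties to obtain jumps of the Picard rank, and Tayou \cite{Tayou} allowed bad reduction.

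The proof in \cite{MT} imports the local estimates of \cite{SSTT,Tayou}. It also extends the arithmetic theory of Borcherds products \cite{HM} to new integral models with level structure. We use no result of these four papers. In particular, the theorem on Picard rank jumps is reproved along the way, since a nonzero geometric Brauer class can die modulo a prime not dividing its order only if the rank jumps.

\subsection{Strategy of the proof}
We add the lattice $\Z^8$ to the primitive cohomology of $X$ and obtain a point $x$ on a Shimura variety of dimension $n=27$. We fix a single Borcherds product $F$ whose zeros are special divisors on which $\alpha$ dies, and we evaluate it at the roughly $\ell^n$ Hecke neighbours of $x$ at a large prime $\ell$.

If the theorem fails, these values are units outside a fixed finite set $S$ of places. By the product formula, the places of $S$ then contribute a constant times $\ell^n\log\ell$. By Jensen's formula, the contribution of one place is a sum of terms $-\log|\theta(\lambda/\ell)|$, where $\theta$ is a fixed linear form on a fixed lattice. Two elementary arguments finish the proof. A linear dependence among lattice vectors shows that, for infinitely many $\ell$, no term exceeds $\ell$. For those $\ell$ the sum is $O(\ell^n)$, because the eight extra variables absorb the quadratic equation satisfied by $\lambda$ and leave a count of points in a box.

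Since $F$ is fixed, its vertical components and the singularities of integral models only affect error terms. We need no explicit Green functions, Eisenstein series, local densities, circle method or Fourier--Jacobi expansions. Besides the Kuga--Satake construction and the Tate conjecture, we quote the existence and integrability of Borcherds products, the theory of degenerating abelian varieties and their de Rham cohomology, and an integral form of the Hodge--Tate decomposition.

Several of the ideas are borrowed. The overall comparison is that of \cite{Charles}. Local lattices of special endomorphisms, and the use of the global estimate as a Diophantine input, are central in \cite{SSTT}. Adding a definite lattice is the embedding trick of \cite{Bor98,HM}, put here to another use. Lemma~\ref{borcherds} is a holomorphic variant of \cite[Theorem 1.1]{Bru17}. Hodge--Tate theory is applied to heights in an isogeny class in \cite{KM}, and the $p$-adic parallel transport of algebraic classes follows \cite{Andre,MP}. Lemma~\ref{gap} is a gap principle of the kind familiar from linear independence criteria.

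\subsection{Organization of the paper}
Section 2 reduces Theorem~\ref{main} to a statement about Frobenius elements. Section 3 constructs $F$, states a global and a local estimate, and deduces the theorem from them. The global estimate is proved in \S 4. The local estimate is proved in \S 5 at archimedean places and in \S 6 at finite places.

\section{K3 surfaces and Brauer classes: a reduction}

\subsection{Lifting the Brauer class}
Fix $\overline K\subset\C$ and an ample class on $X$. Let $P\subset H^2(X(\C),\Z(1))$ be the primitive lattice, with the form $Q(\lambda)=-\frac12\lambda\cup\lambda$ of signature $(19,2)$. A subscript $q$ on a lattice denotes its tensor product with $\Z_q$. We have \cite[Chapter 18]{Huy}
\begin{equation}\label{brauer}
\Br(X_{\overline K})=H^2(X(\C),\Q(1))\big/\bigl(H^2(X(\C),\Z(1))+\NS(X_{\overline K})_\Q\bigr).
\end{equation}
The image of $\alpha$ is therefore represented by $\beta/r$ for some $\beta\in P$ and $r\geq1$.

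\begin{theorem}\label{principal}
Let $\beta\in P$ and $r\geq1$. Infinitely many primes $\fP$ have a Frobenius element with the following property: for every prime $q\mid r$, some positive power of it fixes a vector of the coset
\[\beta+rP_q\subset H^2(X_{\overline K},\Z_q(1)).\]
\end{theorem}

\subsection{Proof of Theorem \ref{main}}
Take $\fP$ as in Theorem~\ref{principal}, of good reduction for $X$ and $\alpha$, and prime to $6r$ and to the order of $\alpha$. Let $q$ be a prime different from the residue characteristic. By the Kummer sequence, the $q$-adic analogue of \eqref{brauer} describes the $q$-primary Brauer groups of both $X_{\overline K}$ and $X_{\overline\fP}$. Smooth and proper base change identifies the two groups $H^2$, and specialization of Brauer classes becomes the quotient map.

The $q$-part of the geometric class of $\alpha$ is zero if $q\nmid r$. If $q\mid r$, it is represented by $\tau/r$ for any $\tau\in\beta+rP_q$. Choose $\tau$ fixed by a power of Frobenius. The Tate conjecture for K3 surfaces \cite{Mad15} puts $\tau$ in $\NS(X_{\overline\fP})\otimes\Q_q$. This proves (1).

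By the Hochschild--Serre spectral sequence, the kernel of $\Br(X_\fP)\to\Br(X_{\overline\fP})$ embeds in $H^1(\F_\fP,\NS(X_{\overline\fP}))$. This group is killed by the order $d$ of Frobenius on the lattice $\NS(X_{\overline\fP})$. By Minkowski's lemma, $d$ is also the order of Frobenius on $\NS(X_{\overline\fP})/3\subset H^2(X_{\overline K},\mu_3)$, so $d$ divides $[K_0:K]$. The lattice has rank at most $22$ and contains an invariant ample class, so each prime $q\mid d$ has $q-1\leq21$, that is, $q\leq19$. This proves (3). Statement (2) is (3) over $K'$.\qed

\medskip
In proving Theorem~\ref{principal} we may replace $K$ by a finite extension. A divisor class is fixed by a power of every Frobenius element, so we may also assume that
\begin{equation}\label{nodivisor}
(\beta+rP)\cap\NS(X_{\overline K})=\emptyset.
\end{equation}

\section{GSpin Shimura varieties: a Borcherds product and its Hecke translates}

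\subsection{The Shimura variety}\label{setup}
For the constructions of this subsection, see \cite[\S 1]{Kudla} and \cite[\S 4]{AGHM}. Give $\Z^8$ the sum of squares form, and put
\[L=P\oplus\Z^8,\qquad V=L_\Q,\qquad G=\mathrm{GSpin}(V).\]
The signature is $(n,2)$ with $n=27$. Write $(\lambda,\mu)=Q(\lambda+\mu)-Q(\lambda)-Q(\mu)$, and let $\cD\subset\mathbb P(V_\C)$ be the period domain.

The Clifford algebra $C(V)$ carries the Kuga--Satake alternating form, for which $V$ acts on the left by self-adjoint operators. By Zarhin's trick, $C(V)^8$ contains a self-dual lattice $H$ stable under $C(L)$. Let $2g$ be its rank. Fix a neat compact open subgroup $\cK=\prod\cK_q$ of $G(\mathbb A_f)$ which preserves $\widehat L$ and $\widehat H$ and acts trivially on $(rL)^\vee/rL$ and on $H/3H$.

The Shimura variety $M$ of level $\cK$ is smooth of dimension $n$ over $\Q$. It has a finite morphism to the Siegel moduli space $\cA_{g,3}$, and hence carries a principally polarized abelian scheme $A$. The Tate module of a geometric fiber $A_z$ is identified with $\widehat H$ up to the action of $\cK$. An endomorphism $\lambda$ of $A_z$ is \emph{special} if it lies in $\widehat L\subset\End(\widehat H)$; then $\lambda\circ\lambda=Q(\lambda)$. At the complex point represented by $(z,h)\in\cD\times G(\mathbb A_f)$, the special endomorphisms are the vectors of $V\cap h\widehat L$ orthogonal to $z$.

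For $m\geq1$, let $Z(m)$ parametrize the pairs $(z,\lambda)$ with $\lambda$ special, $Q(\lambda)=m$ and $\lambda\in\beta+r\widehat L$. It is smooth of dimension $n-1$, finite and unramified over $M$, and defined over $\Q$. We also regard it as a divisor on $M$. Its pullback to $\cD\times\{h\}$ is the sum of the hyperplanes $\lambda^\perp$ for $\lambda\in V\cap h(\beta+r\widehat L)$ with $Q(\lambda)=m$.

After enlarging $K$, the Kuga--Satake construction \cite{Deligne}, \cite[\S 5]{Mad15}, followed by the inclusion $P\subset L$, gives a point $x\in M(K)$. The Galois group acts on $L_q\subset\End(T_qA_x)$ through its natural action on $P_q$ and trivially on $\Z_q^8$. The special endomorphisms of $A_x$ form the lattice $(P\cap\NS(X_{\overline K}))\oplus\Z^8$. By \eqref{nodivisor},
\begin{equation}\label{proper}
x\notin Z(m)\quad\text{for all }m\geq 1.
\end{equation}

For a place $v$ of $K$, let $\C_v$ be the completed algebraic closure of $K_v$. Its absolute value is normalized to extend the usual one on $\R$ or $\Q_p$. Put $n_v=[K_v:\Q_v]/[K:\Q]$. Let $\omega$ be the line bundle of invariant $g$-forms on $A$. For $z\in M(\C_v)$, the line $\omega_z$ has a natural norm. At an archimedean place it is given by $\|s\|^2=|\int_{A_z}s\wedge\bar s|$. At a finite place its unit ball consists of the invariant forms on the semi-abelian model of $A_z$.

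Let $\cA_g^*$ be the minimal compactification of the Siegel moduli space over $\Z$ \cite[Theorem V.2.3]{FC}, and let $\cM^*$ be its normalization in $M$. This scheme is normal, projective and flat over $\Z$. A power of $\omega$ extends to an ample line bundle on it, which induces the above norms at finite places. The generic fiber $M^*$ is the Baily--Borel compactification. Its boundary has dimension at most $1$, so sections of that line bundle over $M$ extend to $M^*$.

\subsection{A Borcherds product}

\begin{lemma}\label{borcherds}
For some $w>0$ there is a section $F$ of $\omega^{w}$ on $M$, defined over $\Q$, such that $\log\|F\|$ is integrable on $M(\C)$ for the invariant measure and
\[\dv F=\sum_m c_mZ(m)\]
with integers $c_m\geq0$, almost all zero.
\end{lemma}

\begin{proof}
Consider the cusp forms of weight $1+n/2$ for the Weil representation of $rL$. This space has a basis with rational Fourier coefficients \cite{McGraw}. For $m\geq1$, let $a_m$ be the functional which gives the $m$-th coefficient of the component $f_\beta$ of a cusp form $f$.

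The convex cone generated by the $a_m$ is their whole real span. Otherwise it lies in a half-space of that span, so some $f$ has $f_\beta\neq0$ and $a_m(f)\geq0$ for all $m$. Then $f_\beta(it)$ is positive and increases as $t$ decreases to $0$, which is impossible for a cusp form. Now choose $m_0$ with $Z(m_0)\neq\emptyset$. Since $-a_{m_0}$ lies in the cone, there is a finite relation $\sum c_ma_m=0$ with integers $c_m\geq0$ and $c_{m_0}>0$.

By \cite[Theorem 3.1]{Bor99} and \cite[Theorem 13.3]{Bor98}, for any such relation a positive multiple of $\sum c_mZ(m)$ is the divisor of a Borcherds product $F$. See \cite[Theorems 1.2 and 1.3]{Kudla} for the formulation on all components of $M$. Since $n\geq3$, the logarithm of the Petersson norm of $F$ is integrable \cite[\S 3]{Kudla}, \cite{Bru04}.

Suitable positive powers of $\omega$ and of the tautological bundle of $\cD$ agree as Hermitian bundles. After passing to a power, $F$ is thus a holomorphic section of a line bundle $\omega^w$ on $M^*_\C$. It has zeros, so $w>0$. Its divisor is defined over $\Q$ and determines it up to a locally constant factor. By Hilbert's Theorem 90 we can rescale $F$ so that it is defined over $\Q$.
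\end{proof}

We fix $F$, with $w$ divisible enough that $\omega^w$ extends to $\cM^*$. Let $Z\subset M$ be its zero locus.

\subsection{Hecke neighbours}
From now on, $\ell$ is a sufficiently large prime with $\ell\equiv1\pmod r$. All implied constants are independent of $\ell$.

The number of isotropic lines in $L/\ell L$ is $d_\ell=\ell^n+O(\ell^{n-1})$. Given such a line, lift a generator to an isotropic vector $e\in L_\ell$, and choose an isotropic $e'\in L_\ell$ with $(e,e')=1$. The element $\gamma=\ell^{-1}ee'+e'e$ of $G(\Q_\ell)$ satisfies
\[\gamma H_\ell=H_\ell+\ell^{-1}eH_\ell,\qquad
\gamma L_\ell\gamma^{-1}=\Z_\ell\,\ell^{-1}e\oplus\Z_\ell\,\ell e'\oplus\langle e,e'\rangle^\perp .\]
The cosets $\gamma\cK_\ell$, one for each line, make up a double coset. It defines a Hecke correspondence $\mathrm T_\ell$ on $M$ over $\Q$, whose two projections are \'etale of degree $d_\ell$. Each $y\in \mathrm T_\ell z$ comes with an isogeny
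\[\varphi:A_z\longrightarrow A_y=A_z/eA_z[\ell]\]
of degree $\ell^g$. It satisfies $\varphi^\vee\varphi=\ell$ and respects the level structures away from $\ell$. We obtain a section of $\omega^{wd_\ell}$, defined over $\Q$, by setting
\[\Psi_\ell(z)=\bigotimes_{y\in \mathrm T_\ell z}\varphi^*F(y).\]

\begin{lemma}\label{hecke}
On $M\smallsetminus Z$ we have $\dv\Psi_\ell=\sum_mc_mZ(m\ell^2)$.
\end{lemma}

\begin{proof}
We compute on $\cD\times\{h\}$, and use $h$ to identify $h\widehat L$ with $\widehat L$. The divisor of $\Psi_\ell$ is $\sum c_{Q(\mu)}\mu^\perp$. The sum is over the pairs $(\gamma,\mu)$ for which $\mu\in V$ lies in $\gamma L_\ell\gamma^{-1}$ at $\ell$ and in $\beta+r\widehat L$ away from $\ell$. If $\mu\in L_\ell$, then $\mu^\perp$ lies over $Z$. Otherwise $\lambda=\ell\mu$ lies in $\beta+r\widehat L$, and its reduction modulo $\ell$ spans the line attached to $\gamma$.

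Conversely, let $\lambda\in V\cap(\beta+r\widehat L)$ have $Q(\lambda)=m\ell^2$ with $c_m>0$. If $\ell$ divides $\lambda$, then $\lambda^\perp$ lies over $Z$. If not, $\lambda$ spans an isotropic line modulo $\ell$. For the corresponding pair $e,e'$, write $\lambda=ae+be'+\ell\lambda_0$, with $a$ a unit and $\lambda_0\in L_\ell$ orthogonal to $e$ and $e'$. Then $\ell^2\mid Q(\lambda)$ gives $\ell^2\mid b$. Hence $\lambda/\ell\in\gamma L_\ell\gamma^{-1}$ for this $\gamma$, and for no other.
\end{proof}

\subsection{Main estimates}
By \eqref{proper} and Lemma~\ref{hecke}, $\Psi_\ell(x)\neq0$. For each place $v$ of $K$ we may therefore regard $\mathrm T_\ell x$ as a cycle in $M(\C_v)$ and define
\[I_v(\ell)=-\sum_{y\in \mathrm T_\ell x}\log\|F(y)\|_v.\]

\begin{proposition}\label{global}
If Theorem~\ref{principal} fails, there is a finite set $S$ of places of $K$ such that
\[\sum_{v\in S}n_vI_v(\ell)=\frac{wg}{2}\,\ell^n\log\ell+O(\ell^n).\]
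\end{proposition}

\begin{proposition}\label{local}
For each place $v$ there are a lattice $\Lambda_v$ of rank at most $n+2$ with a $\Q$-valued quadratic form $Q$, an isometric embedding $\Z^8\subset\Lambda_v$, and a homomorphism $\theta_v:\Lambda_v\to\C_v$ vanishing on $\Z^8$, with the following property. For each $\ell$ there is a finite set $E_v(\ell)\subset\Lambda_v$ such that:
\begin{enumerate}
\item each $\lambda\in E_v(\ell)$ has coordinates $O(\ell)$ in a fixed basis, $\theta_v(\lambda)\neq0$, and $Q(\lambda)=m\ell^2$ for some $m$ with $c_m>0$;
\item writing $c(\lambda)=c_m$ and $\delta_v(\lambda)=\max\{0,-\log|\theta_v(\lambda)/\ell|_v\}$, we have
\[I_v(\ell)=\sum_{\lambda\in E_v(\ell)}c(\lambda)\delta_v(\lambda)+O\bigl(\ell^n+|E_v(\ell)|\bigr).\]
\end{enumerate}
\end{proposition}

\subsection{Proof of Theorem \ref{principal}}
We grant the two propositions, suppose that the theorem fails, and take $S$ as in Proposition~\ref{global}.

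\begin{lemma}\label{count}
We have $|E_v(\ell)|\ll\ell^n$ and, uniformly for $t>0$,
\[|\{\lambda\in E_v(\ell)\mid\delta_v(\lambda)\geq t\}|\ll\ell^ne^{-t}+\ell^{n-1}.\]
\end{lemma}

\begin{proof}
The lattice $\Lambda_v$ has finite index in an orthogonal sum $\Lambda'\oplus\frac1a\Z^8$, where $\Lambda'$ has rank at most $n-6$. The map $\theta_v$ factors through the projection to $\Lambda'$. By Jacobi's formula, an integer $k\geq1$ has $O(k^3)$ representations as a sum of eight squares. So each vector of $\Lambda'$ is the projection of $O(\ell^6)$ elements of $E_v(\ell)$. The projections have coordinates $O(\ell)$, which proves the first bound.

For the second, we may assume $\theta_v\neq0$. Choose a basis of $\Lambda'$ whose first vector is not killed by $\theta_v$, and fix all coordinates but the first, in $O(\ell^{n-7})$ ways. Two values $j,j'$ of the first coordinate for which $\delta_v\geq t$ satisfy $|j-j'|_v\ll|\ell|_ve^{-t}$. If $v$ is archimedean, these values lie in an interval of length $O(\ell e^{-t})$. If $v\mid p$, they lie in one class modulo a power of $p$ which is $\gg e^t$. In both cases there are $O(\ell e^{-t}+1)$ of them.
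\end{proof}

\begin{lemma}\label{gap}
For infinitely many $\ell$, we have $\delta_v(\lambda)\leq\ell$ for all $v\in S$ and all $\lambda\in E_v(\ell)$.
\end{lemma}

\begin{proof}
The terms $\delta_v(\lambda)$ are nonnegative, so the two propositions and the bound on $|E_v(\ell)|$ give
\begin{equation}\label{liouville}
\delta_v(\lambda)\ll\ell^n\log\ell\qquad(v\in S,\ \lambda\in E_v(\ell)).
\end{equation}
Suppose that the lemma is false. Put $J=(n+3)|S|$ and take $\ell_1$ large. By the prime number theorem in progressions, we can choose primes $\ell_2,\dots,\ell_J\equiv1\pmod r$ with
\[\ell_j^{\,n+1}\leq\ell_{j+1}\leq2\ell_j^{\,n+1}.\]
Then $\log\ell_J\ll\log\ell_1$. For each $j$ there are $v_j\in S$ and $\lambda_j\in E_{v_j}(\ell_j)$ with $\delta_{v_j}(\lambda_j)>\ell_j$.

Some place $v$ occurs $n+3$ times. The corresponding vectors of $\Lambda_v$ are linearly dependent. By Cramer's rule they satisfy a nontrivial relation $\sum a_j\lambda_j=0$ whose coefficients are integers of size $\ell_1^{O(1)}$. Each nonzero coefficient thus has $\log|a_j|_v=O(\log\ell_1)$. Let $i$ be the least index with $a_i\neq0$. It is not the only such index, because $\lambda_i\neq0$. Applying $\theta_v$ to the relation gives
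\[\delta_v(\lambda_i)\geq\min_{j>i,\ a_j\neq0}\delta_v(\lambda_j)-O(\log\ell_1)\geq\ell_i^{\,n+1}-O(\log\ell_1).\]
For large $\ell_1$ this contradicts \eqref{liouville}.
\end{proof}

For $\ell$ as in Lemma~\ref{gap} and $v\in S$, Proposition~\ref{local} and Lemma~\ref{count} give
\[I_v(\ell)\ll\ell^n+\int_0^\ell\bigl(\ell^ne^{-t}+\ell^{n-1}\bigr)\,dt\ll\ell^n.\]
This contradicts Proposition~\ref{global}, and Theorem~\ref{principal} follows.\qed

\section{Global estimate}

This section proves Proposition~\ref{global}, so we assume that Theorem~\ref{principal} fails.

\subsection{The places outside $S$}
Let $S$ consist of the places of $K$ above a finite set of places of $\Q$, which contains $\infty$ and the primes dividing $3r$. We take it so large that the following hold away from $S$: both $X$ and $A_x$ have good reduction; no prime has the property in Theorem~\ref{principal}; and the divisor of $F$ on $\cM^*$ has no vertical component.

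\begin{lemma}\label{units}
If $v\notin S$, then $\|F(y)\|_v=1$ for every $y\in \mathrm T_\ell x$.
\end{lemma}

\begin{proof}
Let $\cM\subset\cM^*$ be the normalization in $M$ of $\cA_{g,3}$ over $\Z[1/S]$. The abelian scheme $A$ extends to $\cM$. For $q\mid r$, the sheaf $T_qA$ is lisse on the normal scheme $\cM$. Hence the subsheaf $\beta+rL_q\subset\End(T_qA)$ extends from $M$ to $\cM$.

Since $A_y$ has good reduction, $y$ reduces to a point $\bar y$ of $\cM$. Suppose that $\|F(y)\|_v\neq1$. Then $\bar y$ lies in the closure of $Z$, so it is also the reduction of some $z\in Z(\C_v)$. Reducing the special endomorphism of $A_z$, we get an endomorphism of $A_{\bar y}$ which lies in $\beta+rL_q$ for all $q\mid r$. Conjugation by $\varphi$ gives an element of $\End(A_{\bar x})[1/\ell]$ with the same property. It is defined over a finite field, so it is fixed by a power of Frobenius. Projecting from $L_q$ to $P_q$, we find that $v$ has the property in Theorem~\ref{principal}. This contradicts the choice of $S$.
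\end{proof}

\subsection{The places above $\ell$}
Let $\|\varphi^*\|_v$ be the factor by which $\varphi^*:\omega_y\to\omega_x$ multiplies norms.

\begin{lemma}\label{ht}
If $v\mid\ell$, then $\sum_{y\in \mathrm T_\ell x}\log\|\varphi^*\|_v=O(\ell^{n-1}\log\ell)$.
\end{lemma}

\begin{proof}
Since $\varphi^\vee\varphi=\ell$, we always have $\ell^{-g}\leq\|\varphi^*\|_v\leq1$. It is therefore enough to show that $\|\varphi^*\|_v\geq\ell^{-g/(\ell-1)}$ for all but $O(\ell^{n-1})$ of the points $y$.

Let $\cO$ be the ring of integers of $\C_v$. Let $\Omega_x$ be the module of invariant $1$-forms on the model of $A_x=A_x^\vee$ over $\cO$, and define $\Omega_y$ likewise. The Hodge--Tate map
\[\HT:H_\cO=T_\ell A_x\otimes\cO\longrightarrow\Omega_x\]
is functorial, and its cokernel is killed by $\ell^{1/(\ell-1)}$ \cite[Th\'eor\`eme II.1.1]{Fargues}. Over $\C_v$, its kernel is the summand $\Lie A_x(1)$ of Hodge--Tate weight $1$, and the other summand has weight $0$.

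Since $h^{2,0}(X)=1$, the subrepresentation $L\otimes\C_v$ of $\End(H\otimes\C_v)$ contains a nonzero vector $e_0$ of weight $1$. Such an endomorphism has image in the summand of weight $1$, so $\HT\circ\, e_0=0$. Scale $e_0$ to be primitive in $L\otimes\cO$. The isotropic lines $\langle e\rangle$ of $L/\ell L$ for which $(e,e_0)$ is not a unit lie in a hyperplane, so there are $O(\ell^{n-1})$ of them.

For any other line, the identity $ee_0+e_0e=(e,e_0)$ gives $H_\cO=eH_\cO+e_0H_\cO$. Hence $\HT(eH_\cO)=\HT(H_\cO)$. The image of $\varphi^\vee:T_\ell A_y\to T_\ell A_x$ is $\ell H_\ell+eH_\ell$. By functoriality,
\[\varphi^*\Omega_y\supset\HT(eH_\cO)=\HT(H_\cO)\supset\ell^{1/(\ell-1)}\Omega_x.\]
Taking determinants gives the required bound.
\end{proof}

\subsection{Proof of Proposition \ref{global}}
By the product formula, $\sum_vn_v\log\|s\|_v$ does not depend on the nonzero element $s\in\omega_x$. As $\Psi_\ell(x)$ is a nonzero element of $\omega_x^{wd_\ell}$, it follows that
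\[\sum_vn_v\Bigl(-I_v(\ell)+w\sum_{y\in \mathrm T_\ell x}\log\|\varphi^*\|_v\Bigr)=\sum_vn_v\log\|\Psi_\ell(x)\|_v=O(\ell^n).\]
The factor $\|\varphi^*\|_v$ equals $(\deg\varphi)^{1/2}=\ell^{g/2}$ at archimedean places, and $1$ at finite places not above $\ell$. Lemma~\ref{ht} handles the places above $\ell$. By Lemma~\ref{units}, $I_v(\ell)=0$ for $v\notin S$. The proposition follows.\qed

\section{Archimedean estimates}

We prove Proposition~\ref{local} for archimedean $v$. Represent $x\in M(\C_v)$ by a point of $\cD\times\{h\}$, and put $\Lambda_v=V\cap h\widehat L$. Let $U\subset\cD$ be a small closed coordinate ball centered at this point, which injects into $M(\C)\smallsetminus Z$. Choose a holomorphic generator $\varepsilon(z)$ of the tautological line near $U$, and set
\begin{equation}\label{linearforms}
\theta_v(\lambda)=(\lambda,\varepsilon(x)),\qquad f_\lambda(z)=(\lambda/\ell,\varepsilon(z)).
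\end{equation}
The special endomorphisms of $A_x$ give a copy of $\Z^8$ in the kernel of $\theta_v$.

Let $E_v(\ell)$ be the set of vectors $\lambda$ indexing those hyperplanes of $\sum c_mZ(m\ell^2)$ that meet $U$. Then $\theta_v(\lambda)\neq0$ by \eqref{proper}. The form $Q$ is positive definite on the real vectors orthogonal to any $z\in U$, and $Q(\lambda/\ell)$ takes finitely many positive values. So the vectors $\lambda/\ell$ lie in a fixed compact subset of $V_\R\smallsetminus\{0\}$. This proves (1). It also shows that $|f_\lambda(x)|\ll1$ and that the average of $\log|f_\lambda|$ over $U$ is $O(1)$.

Put $u_\ell(z)=\sum_{y\in \mathrm T_\ell z}\log\|F(y)\|$. The two projections of $\mathrm T_\ell$ are local isometries of degree $d_\ell$, so
\[\int_{M(\C)}|u_\ell|\leq d_\ell\int_{M(\C)}\bigl|\log\|F\|\bigr|\ll\ell^n.\]
In particular, the average of $u_\ell$ over $U$ is $O(\ell^n)$. By Lemma~\ref{hecke}, the function
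\[u_\ell-\sum_{\lambda\in E_v(\ell)}c(\lambda)\log|f_\lambda|\]
on $U$ is the sum of a pluriharmonic function and $wd_\ell\log\|s\|$, where $s$ is a fixed holomorphic generator of $\omega$. Its value at the center therefore differs from its average by $O(\ell^n)$. Since $u_\ell(x)=-I_v(\ell)$, this proves (2).\qed

\section{Non-archimedean estimates}

We prove Proposition~\ref{local} for a place $v$ above a prime $p$. The argument is that of \S 5. De Rham cohomology replaces Betti cohomology, and the supremum on a polydisc replaces the average on a ball. Good and bad reduction are treated together.

\subsection{The lattice}
The representation $V$ gives a horizontal subbundle $\mathbb V_\dR\subset\End(H_1^\dR(A/M))$ of rank $n+2$, with a horizontal quadratic form $Q$ and an isotropic line $\mathrm{Fil}^1$ \cite[\S 4.1]{AGHM}. A special endomorphism of $A_z$ defines a vector of $\mathbb V_{\dR,z}$ orthogonal to $\mathrm{Fil}^1$. On a small closed polydisc $U$ around $x$, horizontal sections converge. They identify all the fibers with $\mathbb V_{\dR,x}\otimes\C_v$.

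\begin{lemma}\label{lattice}
Let $\Lambda_v\subset\mathbb V_{\dR,x}\otimes\C_v$ be the group generated by the special endomorphisms of all the $A_z$ with $z\in U(\overline K_v)$. If $U$ is small enough, $\Lambda_v$ is finitely generated, and $Q$ is $\Q$-valued and positive definite on it. In particular, $\Lambda_v$ has rank at most $n+2$.
\end{lemma}

\begin{proof}
We work over a large finite extension $k$ of $K_v$, with uniformizer $\varpi$. Let $\fU=\mathrm{Spf}\,\cO_k\langle t_1,\dots,t_n\rangle$ be the formal model of $U$. We use three standard facts.
\begin{enumerate}
\item[(a)] If $U$ is small, $A_U$ is the quotient of $\cG_U$ by a lattice $u:Y\to\cG(U)$. Here $\cG$ is an extension of an abelian scheme $B$ over $\fU$ by a split torus $T$. The polarization identifies $Y$ with the character group of $T$, and the valuation of $u$ is a positive definite form on $Y$. The endomorphisms of $A_z$ are those of the $1$-motive $[Y\to\cG_z]$. See \cite[III.7 and IV.5]{FC} and \cite{Raynaud}. In the case of good reduction, $T$ and $Y$ are trivial.
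\item[(b)] The bundle $H_1^\dR(A_U/U)$, with its connection, is functorially the de Rham realization of $[Y\to\cG_U]$ \cite[III.9]{FC}, \cite[\S 1]{Mad19}.
\item[(c)] The de Rham realization of a $1$-motive over a $p$-adic formal base, with its connection, is the value of a crystal attached functorially to its reduction modulo $p^2$ \cite{ABV,AB}.
\end{enumerate}

A unit on a polydisc has constant absolute value. Following \cite{Raynaud}, we can therefore write $u=u_0\cdot\varpi^N$, with $N:Y\to X_*(T)$ and $u_0:Y\to\cG(\fU)$. Then $u_0$ defines a $1$-motive $\cQ$ over $\fU$. An endomorphism of $A_z$ is compatible with the valuation $N$ of $u$, so it is an endomorphism of $\cQ_z$.

The realization in (b) is an extension of $Y\otimes\cO_U$ by the realization of $\cG$, and this extension is additive in $u$. For the constant map $\varpi^N:Y\to T$ it is canonically and horizontally split. So $H_1^\dR(A_U/U)$ is also the realization of $\cQ$ over $U$, compatibly with connections and with endomorphisms of the fibers.

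Shrink $U$ so that $\cQ$ is constant modulo $p^2$. By (c), the parallel transport to $x$ of an endomorphism of $A_z$ is given by the action of its reduction, which lies in
\[\mathcal R=\End\bigl(\cQ_x\otimes\cO_{\overline k}/p^2\bigr).\]
By rigidity, $\mathcal R$ embeds in $\End(Y)\times\End(T)\times\End(B_{\overline\F_p})$. Thus $\mathcal R$ is a finitely generated group, and so is $\Lambda_v$.

Special endomorphisms are self-adjoint for the polarization. Any $\lambda\in\Lambda_v$ therefore comes from an element of $\mathcal R$ which is self-adjoint for $N$ on $Y$ and on the characters of $T$, and for the Rosati involution on $B_{\overline\F_p}$. The number $2g\,Q(\lambda)=\Tr(\lambda^2)$ is the sum of the traces of its square on these three pieces. These traces are nonnegative rational numbers, and they all vanish only if the element is zero. Finally, a basis of $\Lambda_v$ has an invertible Gram matrix, so it is linearly independent over $\C_v$.
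\end{proof}

\subsection{The size of $\Psi_\ell$ on a polydisc}
Since $\ell\neq p$, we have $\|\Psi_\ell(z)\|=\prod_{y\in \mathrm T_\ell z}\|F(y)\|$. This holds for points $z$ with values in any complete valued extension of $\Q_p$.

\begin{lemma}\label{supnorm}
For every fixed polydisc $U$ around $x$, we have
\[\log\sup_U\|\Psi_\ell\|=O(\ell^n).\]
\end{lemma}

\begin{proof}
Below, $C>1$ denotes various constants independent of $\ell$. The norm of $F$ is bounded, because $F$ extends to $M^*$. Hence $\|\Psi_\ell\|\leq C^{d_\ell}$ on all of $M$.

For the lower bound, projective Noether normalization gives a finite surjection $\pi:\cM^*_{\Z_p}\to\mathbb P^n_{\Z_p}$ with $\pi^*\cO(1)=\omega^{aw}$ for some $a\geq1$. The norm of $\Psi_\ell^a$ under $\pi$ is a homogeneous polynomial $R_\ell$ of degree $d_\ell\deg\pi$. Its Gauss norm is the product of the numbers $\|\Psi_\ell(z)\|^a$, where $z$ runs over the $\deg\pi$ geometric points above the Gauss point of $\mathbb P^n$.

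The reduction of such a $z$ has transcendence degree $n$ over $\F_p$. The same is true of each $y\in \mathrm T_\ell z$. Indeed, $\cM^*$ is finite over $\cA_g^*$, and the reduction of a point in $\cA_g^*$ is the moduli point of the abelian part of its semi-abelian reduction. The abelian parts for $y$ and $z$ are related by a polarized isogeny of degree prime to $p$, so their moduli points are algebraic over each other.

Thus $y$ reduces to one of the finitely many generic points of $\cM^*_{\F_p}$. The local rings of $\cM^*$ at these points are discrete valuation rings, so $\|F(y)\|$ belongs to a fixed finite set of positive numbers. The Gauss norm of $R_\ell$ is therefore at least $C^{-d_\ell}$.

As $\pi$ is generically \'etale, $\pi(U)$ contains a polydisc $U'$ in an affine chart, disjoint from the branch locus and from the image of the boundary. An affine change of variables shows that the supremum on $U'$ of a polynomial of degree $D$ is at least $C^{-D}$ times its Gauss norm. So $\|R_\ell\|\geq C^{-d_\ell}$ at some point of $U'$. This value is a product of $\deg\pi$ factors $\|\Psi_\ell(z)\|^a$, and one of them has $z\in U$. Applying the upper bound to the other factors completes the proof.
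\end{proof}

\subsection{Proof of Proposition \ref{local}}
Fix $\Lambda_v$ as in Lemma~\ref{lattice}; it stays the same when we shrink $U$ below. The period map $z\mapsto\mathrm{Fil}^1_z$, from $U$ to the quadric of isotropic lines, is \'etale, as one checks over $\C$. So there are isotropic vectors $\varepsilon_0,\varepsilon_1$ with $(\varepsilon_0,\varepsilon_1)=1$, and a local coordinate $z\in\langle\varepsilon_0,\varepsilon_1\rangle^\perp\simeq\C_v^n$ centered at $x$, such that $\mathrm{Fil}^1_z$ is spanned by
\[\varepsilon(z)=\varepsilon_0+z-Q(z)\varepsilon_1.\]
Replace $U$ by a small polydisc $|z|\leq\rho$, disjoint from $Z$, on which $\omega$ has a generator $s$. Define $\theta_v$ and $f_\lambda$ by \eqref{linearforms}. Again $\Z^8\subset\ker\theta_v$.

Let $E_v(\ell)\subset\Lambda_v$ be the set of vectors that come from a point of $Z(m\ell^2)$ over $U$, for some $m$ with $c_m>0$. Their coordinates are $O(\ell)$, because $Q$ is positive definite. For $\lambda\in E_v(\ell)$, write $\lambda/\ell=b\varepsilon_0+\lambda_0+a\varepsilon_1$ with $\lambda_0\in\langle\varepsilon_0,\varepsilon_1\rangle^\perp$. Then
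\[f_\lambda(z)=a+(\lambda_0,z)-bQ(z),\qquad m=Q(\lambda_0)+ab.\]
The coefficients $a,b,\lambda_0$ are bounded, since $\Lambda_v$ is finitely generated and $|\ell|_v=1$. As $f_\lambda$ has a zero in $U$, we have $|a|\ll\rho$. Only finitely many $m$ occur, so for small $\rho$ we get $|Q(\lambda_0)|=|m|$, and hence $|\lambda_0|\asymp1$. The linear term of $f_\lambda$ then has supremum $\asymp\rho$ on $U$, while the quadratic term is $O(\rho^2)$.

Fix $\rho$ small enough, independently of $\ell$, that the linear term dominates. Then $\log\sup_U|f_\lambda|=O(1)$. By Weierstrass preparation, the divisor of $f_\lambda$ is a graph over a polydisc of dimension $n-1$, so it is reduced and irreducible.

The vector $\lambda$ is locally constant on $Z(m\ell^2)\times_MU$, because endomorphisms are horizontal. The part of this space with a given $\lambda$ is finite over $U$ and has dimension $n-1$. It maps injectively into the zero locus of $f_\lambda$, since an endomorphism is determined by its de Rham realization. So it maps onto that locus, with degree one. It follows from \eqref{proper} that $\theta_v(\lambda)\neq0$, which completes (1).

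By Lemma~\ref{hecke}, we now have on $U$
\[\Psi_\ell=\xi\,s^{wd_\ell}\prod_{\lambda\in E_v(\ell)}f_\lambda^{\,c(\lambda)}\]
for a unit $\xi$. The absolute value of $\xi$ is constant, $\log\|s\|$ is bounded, and the supremum norm on a polydisc is multiplicative. Therefore
\[-I_v(\ell)=\log\|\Psi_\ell(x)\|=\log\sup_U\|\Psi_\ell\|+\sum_{\lambda\in E_v(\ell)}c(\lambda)\log\frac{|f_\lambda(x)|}{\sup_U|f_\lambda|}+O(\ell^n).\]
Together with Lemma~\ref{supnorm}, this proves (2).\qed

\begin{thebibliography}{AGHM18}

\bibitem[And90]{Andre}
Y.~Andr\'e, $p$-adic Betti lattices, in \emph{$p$-adic analysis (Trento, 1989)}, Lecture Notes in Math. 1454, Springer, 1990, 23--63.

\bibitem[ABV05]{ABV}
F.~Andreatta and L.~Barbieri-Viale, Crystalline realizations of 1-motives, \emph{Math. Ann.} 331 (2005), 111--172.

\bibitem[AB11]{AB}
F.~Andreatta and A.~Bertapelle, Universal extension crystals of 1-motives and applications, \emph{J. Pure Appl. Algebra} 215 (2011), 1919--1944.

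\bibitem[AGHM18]{AGHM}
F.~Andreatta, E.~Goren, B.~Howard and K.~Madapusi Pera, Faltings heights of abelian varieties with complex multiplication, \emph{Ann. of Math.} 187 (2018), 391--531.

\bibitem[Aut03]{Autissier}
P.~Autissier, Hauteur des correspondances de Hecke, \emph{Bull. Soc. Math. France} 131 (2003), 421--433.

\bibitem[Bor98]{Bor98}
R.~Borcherds, Automorphic forms with singularities on Grassmannians, \emph{Invent. Math.} 132 (1998), 491--562.

\bibitem[Bor99]{Bor99}
R.~Borcherds, The Gross--Kohnen--Zagier theorem in higher dimensions, \emph{Duke Math. J.} 97 (1999), 219--233; correction, 105 (2000), 183--184.

\bibitem[Bru04]{Bru04}
J.~H.~Bruinier, Two applications of the curve lemma for orthogonal groups, \emph{Math. Nachr.} 274/275 (2004), 19--31.

\bibitem[Bru17]{Bru17}
J.~H.~Bruinier, Borcherds products with prescribed divisor, \emph{Bull. Lond. Math. Soc.} 49 (2017), 979--987.

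\bibitem[Cha18]{Charles}
F.~Charles, Exceptional isogenies between reductions of pairs of elliptic curves, \emph{Duke Math. J.} 167 (2018), 2039--2072.

\bibitem[DFW26]{DFW}
C.~David, Y.~Fu and T.~Wang, Lower bound for primes of isogenous reduction of elliptic curves, arXiv:2612.09208.

\bibitem[Del72]{Deligne}
P.~Deligne, La conjecture de Weil pour les surfaces K3, \emph{Invent. Math.} 15 (1972), 206--226.

\bibitem[FC90]{FC}
G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[Far08]{Fargues}
L.~Fargues, L'isomorphisme entre les tours de Lubin--Tate et de Drinfeld et applications cohomologiques, in Progr. Math. 262, Birkh\"auser, 2008, 1--325.

\bibitem[FHV22]{FHV}
S.~Frei, B.~Hassett and A.~V\'arilly-Alvarado, Reduction of Brauer classes on K3 surfaces, rationality and derived equivalence, \emph{J. Reine Angew. Math.} 792 (2022), 289--305.

\bibitem[HM20]{HM}
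B.~Howard and K.~Madapusi Pera, Arithmetic of Borcherds products, \emph{Ast\'erisque} 421 (2020), 187--297.

\bibitem[Huy16]{Huy}
D.~Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge University Press, 2016.

\bibitem[KM]{KM}
M.~Kisin and L.~Mocz, Heights in the isogeny class of an abelian variety, preprint.

\bibitem[Kud03]{Kudla}
S.~Kudla, Integrals of Borcherds forms, \emph{Compositio Math.} 137 (2003), 293--349.

\bibitem[Mad15]{Mad15}
K.~Madapusi Pera, The Tate conjecture for K3 surfaces in odd characteristic, \emph{Invent. Math.} 201 (2015), 625--668.

\bibitem[Mad19]{Mad19}
K.~Madapusi Pera, Toroidal compactifications of integral models of Shimura varieties of Hodge type, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 52 (2019), 393--514.

\bibitem[MP12]{MP}
D.~Maulik and B.~Poonen, N\'eron--Severi groups under specialization, \emph{Duke Math. J.} 161 (2012), 2167--2206.

\bibitem[MT23]{MT}
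D.~Maulik and S.~Tayou, Vanishing of Brauer classes on K3 surfaces under reduction, arXiv:2303.16401.

\bibitem[McG03]{McGraw}
W.~McGraw, The rationality of vector valued modular forms associated with the Weil representation, \emph{Math. Ann.} 326 (2003), 105--122.

\bibitem[Ray94]{Raynaud}
M.~Raynaud, 1-motifs et monodromie g\'eom\'etrique, \emph{Ast\'erisque} 223 (1994), 295--319.

\bibitem[SSTT22]{SSTT}
A.~N.~Shankar, A.~Shankar, Y.~Tang and S.~Tayou, Exceptional jumps of Picard ranks of reductions of K3 surfaces over number fields, \emph{Forum Math. Pi} 10 (2022), e21.

\bibitem[Tay25]{Tayou}
S.~Tayou, Picard rank jumps for K3 surfaces with bad reduction, \emph{Algebra Number Theory} 19 (2025).

\end{thebibliography}

\end{document}
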